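# The irrationality of $\zeta_q(3)$ and of $\sum 1/F_n^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1/q$ be an integer other than $0,\pm1$. We prove that the $q$-Apéry constant $\zeta_q(3)$ is irrational. In fact $1,\zeta_q(1),\zeta_q(2),\zeta_q(3)$ are linearly independent over $\mathbb Q$, and so are $1,\zeta_q(2),\zeta_q(3),\zeta_q(4)$. The same construction shows that the Erdős–Borwein constant is not quadratic, that the $q$-Catalan constant is irrational, and that the sum of the reciprocal cubes of the Fibonacci numbers is irrational.

## 1. Introduction

Fix an integer $b$ with $|b|\ge2$. For $q=1/b$ put
$$\zeta_q(s)=\sum_{n\ge1}\frac{n^{s-1}q^n}{1-q^n},\qquad \beta_q(s)=\sum_{n\ge1}\frac{n^{s-1}q^n}{1+q^{2n}} .$$
Let $F_n$ denote the Fibonacci numbers.

### Previous results

- Erdős [E] proved that $\zeta_q(1)$ is irrational for $b\ge2$. See Borwein [Bo] for general $b$.
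- Nesterenko [N] proved that $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ are algebraically independent.
- Postelmans and Van Assche [PV] proved that $1,\zeta_q(1),\zeta_q(2)$ are linearly independent over $\mathbb Q$.
- Krattenthaler, Rivoal and Zudilin [KRZ] proved that one of $\zeta_q(3),\zeta_q(5),\dots,\zeta_q(11)$ is irrational. Jouhet and Mosaki [JM1] shortened the list to $\zeta_q(3),\zeta_q(5),\zeta_q(7),\zeta_q(9)$.
- Jouhet and Mosaki [JM2] proved that one of $\beta_q(2),\beta_q(4),\dots,\beta_q(20)$ is irrational.
- André-Jeannin [A] proved that $\sum F_n^{-1}$ is irrational. The sums $\sum F_n^{-2k}$, $k\ge1$, are transcendental [DNNS].

The irrationality of $\zeta_q(3)$ itself is left open in [KRZ] and [Z1, §6]. To my knowledge it has not been proved for any $b$.

### New results

**Theorem 1.** Let $q=1/b$.

(a) The numbers $1,\zeta_q(1),\zeta_q(2),\zeta_q(3)$ are linearly independent over $\mathbb Q$.

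(b) The numbers $1,\zeta_q(2),\zeta_q(3),\zeta_q(4)$ are linearly independent over $\mathbb Q$.

(c) The irrationality exponent of $\zeta_q(3)$ is at most $66\pi^2/(22\pi^2-167)<13$.

**Theorem 2.** The number $\zeta_{1/b}(1)=\sum_{n\ge1}1/(b^n-1)$ is not a quadratic irrational.

**Theorem 3.** The numbers $1,\beta_{1/b}(1),\beta_{1/b}(2)$ are linearly independent over $\mathbb Q$.

**Theorem 4.** The number $\sum_{n\ge1}F_n^{-3}$ is irrational.

The estimates below do not reach $\zeta_q(5)$, nor the joint independence of the five numbers in Theorem 1.

### The method and related work

In his computation of the local index formula for $SU_q(2)$, Connes [C, Theorem 6] found that the cochain relating the Chern character to its local form takes values proportional to
$$q^{-2r}\big(q^2R_r(q^2)-\zeta_{q^2}(2)\big).$$
Here $R_r$ is a rational function with poles only at roots of unity. These values are regularized traces, given by double lattice sums. He observed that they stay bounded, so the exponentially large multiple of the Lambert series is cancelled by its rational part.

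Our remainders have a similar shape, with two indices:
$$M_{jk}=q^{-jk}\big(\xi-R_{jk}(q)\big).$$
Their expression as double lattice sums makes $\det(M_{jk})$ very small. The denominator of the determinant is computed locally, at one root of unity at a time. No operator algebra is needed in the proofs.

The use of determinants for $q$-series goes back to Bézivin [Be]. It was developed by Krattenthaler, Rochev, Väänänen and Zudilin [KRVZ], who extracted cyclotomic factors, and by Zudilin [Z1, Z2]. Estimating the denominator of a whole determinant rather than of its entries is also central to Fauzan's proof that $\zeta(5)$ is irrational [F]; see the account in [L]. Our non-vanishing lemma is a zero estimate of Shidlovskii type.

## 2. The matrix of remainders

Let $s\ge1$, and let $w\ne0$ be an integer-valued polynomial of degree less than $s$. Put
$$W(y)=\sum_{n\ge1}w(n)y^n.$$
Then $(1-y)^sW(y)\in\mathbb Z[y]$ has degree at most $s$, and $y=1$ is a pole of $W$. The expansion at infinity is
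$$W(y)=-\sum_{n\ge0}w(-n)y^{-n}.\tag{1}$$
This follows from the case $w=1$ by applying powers of $y\,d/dy$.

Let $q,\alpha,\eta$ be nonzero elements of a field of characteristic zero. Assume that $q$ is not a root of unity and that $\alpha q^n\neq1$ and $\eta q^n\ne1$ for $n\ge1$. For $X$ in the field, $n\ge 1$ and $j,k\ge0$, define
$$f_n=w(n)\alpha^n\frac{\eta q^n}{1-\eta q^n},\qquad x_k=\eta^{-k}\Big(X-\sum_{i=1}^k\eta^iW(\alpha q^i)\Big),$$
$$M_{jk}(X)=q^{-jk}\Big(x_k-\sum_{n=1}^jf_nq^{nk}\Big).$$
With $f(y)=\sum_{n\ge1}f_ny^n$ we have
$$f(y)-\eta f(qy)=\eta W(\alpha qy),\qquad x_k-\eta x_{k+1}=\eta W(\alpha q^{k+1}).\tag{2}$$
For $h\ge1$ let $M(X)$ be the matrix with rows $0\le j<h$ and columns $0\le k<h+s$.

**Lemma 1.** For every $X$, the matrix $M(X)$ has rank $h$.

*Proof.* Suppose that $\sum_jc_jM_{jk}=0$ for all $k<h+s$, with the $c_j$ not all zero. Put
$$P(y)=\sum_jc_jy^{h-1-j}\ne0,\qquad Q(y)=\sum_jc_jy^{h-1-j}\sum_{n=1}^jf_ny^n.$$
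Both have degree at most $h-1$. Moreover $Pf-Q=O(y^h)$ as a formal series, and $P(q^k)x_k=Q(q^k)$ for $0\le k<h+s$.

The polynomial
$$(1-\alpha qy)^s\big[Q(y)P(qy)-\eta Q(qy)P(y)-\eta W(\alpha qy)P(y)P(qy)\big]$$
has degree at most $2h+s-2$. By (2), it vanishes to order at least $h$ at $0$, and it vanishes at $q^k$ for $0\le k\le h+s-2$. This gives $2h+s-1$ zeros, so the polynomial is zero. Hence $R=Q/P$ satisfies
$$R(y)-\eta R(qy)=\eta W(\alpha qy).$$

The right side has exactly one pole in $\alpha^{-1}q^{\mathbb Z}$. So the finite set $S$ of integers $m$ for which $\alpha^{-1}q^m$ is a pole of $R$ is nonempty. But then the left side has poles at the two distinct points with $m=\max S$ and $m=\min S-1$. This is a contradiction. ∎

From now on $\Delta(X)$ denotes an $h\times h$ minor of $M(X)$. All estimates are uniform in the choice of columns, and $h\to\infty$. Implied constants may depend on $w,s,q,\alpha,\eta$.

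## 3. Size estimates

Call a list of integers *$m$-sparse* if no value occurs in it more than $m$ times. Let $u_1,\dots,u_r\ge0$ be $m$-sparse and let $v_1,\dots,v_r\ge0$ be distinct integers. The rearrangement inequality gives
$$\sum_\nu u_\nu v_\nu\ \ge\ \sum_{\nu=0}^{r-1}\lfloor\nu/m\rfloor(r-1-\nu)\ \ge\ \frac{r^3}{6m}-r^2.\tag{3}$$

**Lemma 2.** Let $q,\alpha,\eta\in\mathbb C$ satisfy $|q|,|\alpha q|,|\eta q|<1$. Put
$$\xi=f(1)=\sum_{i\ge1}\eta^iW(\alpha q^i),\qquad \gamma_s=\frac16+\frac1{3s}.$$
Every $r\times r$ minor of $M(\xi)$ has absolute value at most $e^{O(h^2)}|q|^{\gamma_sr^3}$. Moreover, for every $X\in\mathbb C$,
$$|\Delta(X)|\le e^{O(h^2)}\max_{0\le r\le h}|X-\xi|^{h-r}\,|q|^{\gamma_sr^3-(h^3-r^3)/3}.\tag{4}$$

*Proof.* For $X=\xi$, (2) gives $x_k=f(q^k)$. Therefore
$$M_{jk}(\xi)=\sum_{n\ge1}f_{n+j}q^{nk}=\sum_{n,i\ge1}w(n+j)\,\alpha^{n+j}\eta^i\,q^{ji+in+nk}.$$
Write $w(n+j)=\sum_{0\le a<s}j^aw_a(n)$. Then $M(\xi)=ABC$, where
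$$A_{j,(i,a)}=\alpha^jj^aq^{ji},\qquad B_{(i,a),n}=w_a(n)\alpha^n\eta^iq^{in},\qquad C_{n,k}=q^{nk}.$$
We have $|B_{(i,a),n}|=\kappa_{i,a,n}|q|^{(i-1)(n-1)}$, where the numbers $\kappa_{i,a,n}=|w_a(n)|\,|\alpha q|^n|\eta q|^i/|q|$ have a finite sum $\kappa$.

By the Cauchy–Binet formula, which applies by absolute convergence, an $r\times r$ minor equals
$$\sum_{I,N}\det A_I\,\det B_{I,N}\,\det C_N.$$
Here $I$ runs over sets of $r$ pairs $(i,a)$, and $N$ runs over sets of $r$ positive integers. The first coordinates of the pairs in $I$ form an $s$-sparse list. Applying (3) to each term of each determinant gives
$$|\det A_I|\le e^{O(h^2)}|q|^{r^3/(6s)},\qquad |\det C_N|\le e^{O(h^2)}|q|^{r^3/6},$$
$$\sum_{I,N}|\det B_{I,N}|\le\kappa^r|q|^{r^3/(6s)-r^2}.$$
This proves the first assertion.

Next, $M(X)=M(\xi)+(X-\xi)V$ with $V_{jk}=\eta^{-k}q^{-jk}$. Since $jk\le(j^2+k^2)/2$, a minor of $V$ of size $h-r$ is at most $e^{O(h^2)}|q|^{-(h^3-r^3)/3}$. Expanding $\Delta(X)$ into at most $4^h$ products of complementary minors gives (4). ∎

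**Lemma 3.** Let $N=(N_{jk})$ be a square matrix with $0\le j<h$, where $k$ runs over $h$ distinct nonnegative integers. Suppose that
$$N_{jk}=\sum_{n\ge0}u_{jn}\tau^{nk}+e_k\tau^{jk}.$$

(i) Let $\tau=t^d$ with $d\ge1$. Let $u_{jn},e_k\in\mathbb Q[X][[t]]$, with $u_{jn}\to0$ $t$-adically as $n\to\infty$. Then $\det N$ has order at least $d(h^3/12-h^2)$ in $t$. If all $e_k$ vanish, the order is at least $d(h^3/6-h^2)$.

(ii) Let $\tau,u_{jn}\in\mathbb C$, with $0<|\tau|<1$, all $e_k=0$, and $\sum_n|u_{jn}|\le U$. Then $|\det N|\le h!\,U^h|\tau|^{h^3/6-h^2}$.

*Proof.* Expand $\det N$ by multilinearity into determinants whose rows have the form $(\tau^{nk})_k$ or $(e_k\tau^{nk})_k$. In a nonzero determinant no row is repeated. So the exponents $n$ form a $2$-sparse list, and a $1$-sparse list if all $e_k$ vanish. Now apply (3). ∎

## 4. Clearing denominators

In each application $q,\alpha,\eta$ will be signed integer powers of one parameter $t$. Treat $t$ and $X$ as indeterminates. Then $\Delta$ has degree at most $h$ in $X$. Each of its coefficients is an element of $\mathbb Z[t]$ divided by a power of $t$ and a product of cyclotomic polynomials $\Phi_m(t)$. The *order* of $\Delta$ at a point means the least order of these coefficients.

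Let $D=t^{e_0}\prod_{m\ge1}\Phi_m(t)^{e_m}$ be a finite product with integer exponents of either sign. Division by a monic polynomial preserves integrality. Hence:

- if $D\Delta$ has no pole at a root of unity, then $D\Delta\in\mathbb Z[t^{\pm1},X]$;
- if it also has no pole at $0$, then $D\Delta\in\mathbb Z[t,X]$.

In the second case we call $D$ a *clearing factor*. All our factors will satisfy $\sum_{m\ge1}|e_m|=O(h^2\log h)$.

The formula $\Phi_m(t)=\prod_{d\mid m}(t^d-1)^{\mu(m/d)}$ shows, uniformly in $m$, that $\log|\Phi_m(t)|=\varphi(m)\log|t|+O_t(1)$ for $|t|>1$, and that $\log|\Phi_m(t)|=O_t(1)$ for $|t|<1$. In particular
$$|D(b)|=|b|^{\deg D+o(h^3)}.\tag{5}$$

We also use two standard asymptotic formulas, the first for any continuous $g$:
$$\sum_{l\le h}\varphi(l)g(l/h)=\frac{6h^2}{\pi^2}\int_0^1ug(u)\,du+o(h^2),\qquad \sum_{\substack{d\le x\\ d\text{ odd}}}\varphi(d)\sim\frac{2x^2}{\pi^2}.\tag{6}$$

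**A row operation.** Fix $l\ge1$. Write $j=a+l\mu$ with $0\le a<l$, so that $\mu=\lfloor j/l\rfloor$. For a sequence $g$ put
$$(\nabla g)(j)=\sum_{\nu=0}^{\mu}(-1)^{\mu-\nu}\binom\mu\nu g(a+l\nu).$$
Applied to the row index, $\nabla$ is unitriangular, so it does not change $\Delta$.

Write $M=G-H$, where
$$G_{jk}=q^{-jk}x_k,\qquad H_{jk}=\sum_{n=1}^jf_nq^{-(j-n)k}.$$
Then $(\nabla G)_{jk}=x_kq^{-ak}(q^{-lk}-1)^\mu$.

Suppose that $\alpha=1$ and that $q$ is a primitive $l$-th root of unity at the point $t=\omega$. There $x_k$ is regular for $k<l$, and has a pole of order at most $s$ otherwise. Writing $[\,\cdot\,]$ for the indicator of a condition, we get
$$\operatorname{ord}_\omega(\nabla G)_{jk}\ge\mu-s[k\ge l].\tag{7}$$

## 5. Denominators for the $q$-zeta values

In this section $q=1/t$ and $\alpha=\eta=1$. Thus $f_n=w(n)/(t^n-1)$.

**Proposition 4.** There is a clearing factor $D$ with $\deg D\le(c+o(1))h^3$, where

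(A) $c=\dfrac{61}{18\pi^2}-\dfrac1{12}$ if $s=3$;

(B) $c=\dfrac{s+7/4-s^{-2}}{\pi^2}-\dfrac13$ if $s\ge2$ and $w(0)=0$;

(C) $c=\dfrac3{2\pi^2}-\dfrac1{12}$ if $s=1$.

*Proof.* We bound the order of $\Delta$ from below at $0$ and at each root of unity. The exponents of $D$ are the negatives of these bounds, rounded up.

**The point $t=0$.** By (1),
$$x_k=X+kw(0)+\sum_{n\ge1}\frac{w(-n)t^n}{1-t^n}\,(1-t^{nk}).$$
Also $f_n\in\mathbb Z[[t]]$. So Lemma 3(i) applies with $\tau=t$ and $e_k=kw(0)$. It gives
$$\operatorname{ord}_0\Delta\ge\frac{h^3}{12}-h^2\quad\text{always},\qquad \operatorname{ord}_0\Delta\ge\frac{h^3}6-h^2\quad\text{if }w(0)=0.\tag{8}$$

**Roots of unity.** Let $\omega$ have order $l$. The function $f_n$ has at most a simple pole at $\omega$, and is regular there for $n<l$. Hence
$$\operatorname{ord}_\omega(\nabla H)_{jk}\ge-[\mu\ge1].\tag{9}$$
For $l\ge h+s$ the determinant has no pole at $\omega$. For $h<l<h+s$ the pole has order at most $s^2$, and these $l$ contribute $O(h)$ to $\deg D$. So assume $l\le h$, and put $u=l/h$.

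*Case (A).* By (7) and (9), the quantity $-\operatorname{ord}_\omega(\nabla M)_{jk}$ is at most each of
$$3[k\ge l]+[\mu\ge1],\qquad 1+[k\ge l]+[\mu=0],\qquad 1+(2-\mu)_+ .$$
Sum each bound along any term of the determinant. This gives
$$-\operatorname{ord}_\omega\Delta\le h\min\{4(1-u),\,2,\,1+3u\}+O(1).$$
The corresponding integral in (6) is
$$\int_0^{1/3}u(1+3u)\,du+\int_{1/3}^{1/2}2u\,du+\int_{1/2}^14u(1-u)\,du=\frac5{54}+\frac5{36}+\frac13=\frac{61}{108}.$$
Together with (8), this proves (A).

*Case (B).* We first show that
$$\operatorname{ord}_\omega(\nabla H)_{jk}\ge\mu-s.\tag{10}$$
Here a *quasi-polynomial* of degree at most $d$ is a sequence that is a polynomial of degree at most $d$ on each residue class modulo $l$. Put $t=\omega e^\varepsilon$. Then
$$f_n=\sum_{r\ge-1}c_r(n)\,n^rw(n)\,\varepsilon^r,$$
where each $c_r$ has period $l$. The coefficient of $\varepsilon^r$ is a quasi-polynomial in $n$ of degree at most $r+s-1$. For $r=-1$ this uses $w(0)=0$. For fixed $k$, the coefficient of $\varepsilon^r$ in $t^{mk}$ is a quasi-polynomial in $m$ of degree at most $r$.

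If $g_1,g_2$ are quasi-polynomials of degrees at most $d_1,d_2$, then $\sum_{n=1}^jg_1(n)g_2(j-n)$ is a quasi-polynomial in $j\ge0$ of degree at most $d_1+d_2+1$. Indeed, its generating function is a proper rational function with denominator $(1-z^l)^{d_1+d_2+2}$.

It follows that the coefficient of $\varepsilon^r$ in $H_{jk}$ is a quasi-polynomial in $j$ of degree at most $r+s$. The operator $\nabla$ annihilates it whenever $\mu>r+s$. This proves (10).

Combining (7), (9) and (10), we obtain
$$\operatorname{ord}_\omega(\nabla M)_{jk}\ge\mu-s+[k<l]\,g(\mu),\qquad g(\mu)=(s-1-\mu)_++[\mu=0].$$
At least $l-s$ of the chosen columns have $k<l$. The function $g$ is nonincreasing and takes values in $[0,s]$. Therefore
$$\operatorname{ord}_\omega\Delta\ge\sum_{j<h}\lfloor j/l\rfloor-sh+\sum_{j=h-l}^{h-1}g(\lfloor j/l\rfloor)-s^2 .$$
Since $\sum_{j=h-l}^{h-1}\lfloor j/l\rfloor=h-l$, the sum involving $g$ is at least $(sl-h)_++(2l-h)_+$.

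Now multiply by $\varphi(l)$ and sum over $l\le h$. We use (6) and the identities
$$\sum_l\varphi(l)\lfloor j/l\rfloor=\frac{j(j+1)}2,\qquad\int_0^1u(su-1)_+\,du=\frac s3-\frac12+\frac1{6s^2}.$$
The integral equals $5/24$ at $s=2$. The roots of unity thus contribute to $h^{-3}\deg D$ at most
$$-\frac16+\frac6{\pi^2}\Big(\frac s2-\frac s3+\frac12-\frac1{6s^2}-\frac5{24}\Big)+o(1)=-\frac16+\frac{s+7/4-s^{-2}}{\pi^2}+o(1).$$
Together with (8), this proves (B).

*Case (C).* All entries of $M$ have at most simple poles at $\omega$. So $-\operatorname{ord}_\omega\Delta$ is at most the rank of the matrix of residues.

The residue of $G_{jk}$ has period $l$ in $j$, and the residue of $H_{jk}$ has period $l$ in $k$. So the rank is at most $2l$. Both residues vanish when $j<l$ and $k<l$, so the rank is also at most $2(h-l)+1$. Since $\int_0^12u\min\{u,1-u\}\,du=1/4$, (6) and (8) give (C). ∎

## 6. Proofs of Theorems 1 and 2

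We keep the parameters of Section 5 and set $t=b$. Then $\xi=\sum_{n\ge1}w(n)/(b^n-1)$.

**Theorem 1(a) and (b).** A nontrivial linear relation gives a nonzero $w\in\mathbb Z[n]$ for which $\xi\in\mathbb Z$. In (a) we take $s=3$. In (b) we take $s=4$, and $w(0)=0$.

By Lemma 1 we can choose the columns so that $\Delta(\xi)\ne0$. Then $D(b)\Delta(\xi)$ is a nonzero integer. By Lemma 2, Proposition 4 and (5),
$$1\le|D(b)\Delta(\xi)|\le|b|^{-(\gamma_s-c-o(1))h^3}.$$
In (a),
$$\gamma_3-c=\frac{13}{36}-\frac{61}{18\pi^2}>0,\quad\text{because }\pi^2>\frac{122}{13}=9.38\ldots$$
In (b),
$$\gamma_4-c=\frac7{12}-\frac{91}{16\pi^2}>0,\quad\text{because }\pi^2>\frac{39}4=9.75.$$
For large $h$ this is a contradiction. ∎

**Theorem 1(c).** Take $w=n^2$ and $s=3$, and use case (B). Put
$$\theta=\gamma_3-c=\frac{11}{18}-\frac{167}{36\pi^2}>0,$$
and fix $0<\theta'<\theta$. Let $X$ be a rational number with large denominator $v$. Let $h$ be the least positive integer with $|b|^{\theta'h^2}\ge v$. Choose the columns so that $\Delta(X)\ne0$.

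Suppose that $|X-\xi|\le|b|^{-11h^2/6}$. For $0\le r\le h$ we have
$$(\gamma_3+\tfrac13)(h^3-r^3)=\tfrac{11}{18}(h^3-r^3)\le\tfrac{11}6h^2(h-r).$$
So (4) gives $|\Delta(X)|\le e^{O(h^2)}|b|^{-\gamma_3h^3}$. The nonzero integer $v^hD(b)\Delta(X)$ then has absolute value at most $|b|^{(\theta'-\theta+o(1))h^3}$. This is impossible for large $v$.

Hence $|X-\xi|>v^{-11/(6\theta')-o(1)}$. Letting $\theta'\to\theta$ gives the exponent $11/(6\theta)=66\pi^2/(22\pi^2-167)=12.99\ldots$ ∎

**Theorem 2.** Take $w=1$ and $s=1$, so that $\gamma_1=1/2$. Suppose that $\xi$ is quadratic, with conjugate $\xi'$. Choose an integer $v\ge1$ such that $v\xi$ is an algebraic integer, and choose the columns so that $\Delta(\xi)\ne0$.

Then $v^hD(b)\Delta(\xi)$ is a nonzero algebraic integer of $\mathbb Q(\xi)$, with conjugate $v^hD(b)\Delta(\xi')$. Lemma 2 gives
$$|\Delta(\xi)|\le e^{O(h^2)}|b|^{-h^3/2},\qquad|\Delta(\xi')|\le e^{O(h^2)}|b|^{h^3/3}.$$
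By case (C), the norm has absolute value at most
$$|b|^{(2c-1/6+o(1))h^3}=|b|^{(3/\pi^2-1/3+o(1))h^3}.$$
This tends to $0$ because $\pi^2>9$, a contradiction. ∎

## 7. Proof of Theorem 3

Take $q=t^{-2}$, $\alpha=t$, $\eta=-1$ and $s=2$. Then $f_n=-w(n)t^n/(t^{2n}+1)$. A nontrivial relation among $1,\beta_{1/b}(1),\beta_{1/b}(2)$ gives a nonzero $w\in\mathbb Z[n]$ of degree at most $1$ with $\xi\in\mathbb Z$ at $t=b$.

Choose the columns so that $\Delta(\xi)\ne0$. Since $\gamma_2=1/3$, Lemma 2 gives
$$|\Delta(\xi)|\le e^{O(h^2)}|b|^{-2h^3/3}.$$

Now let $t$ be an indeterminate, and put $g_n=w(-n)t^n/(1+t^{2n})$. By (1),
$$x_k=(-1)^k\Big(X-\sum_{n\ge0}g_n\Big)+\sum_{n\ge0}g_nt^{2nk}.$$
Lemma 3(i) with $\tau=t^2$ gives $\operatorname{ord}_0\Delta\ge h^3/6-2h^2$.

To remove the poles at roots of unity, multiply row $j$ and column $k$ respectively by
$$\prod_{d\le j}\Phi_{4d}(t)\qquad\text{and}\qquad\prod_{\substack{d<2k\\ d\text{ odd}}}\Phi_d(t)^2.$$
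We have $\varphi(4d)=2\varphi(d)$ for odd $d$ and $\varphi(4d)=4\varphi(d)$ for even $d$. By (6), the two degrees are asymptotic to $8j^2/\pi^2$ and $16k^2/\pi^2$.

So there is a clearing factor $D$ of degree at most $(8/\pi^2-1/6+o(1))h^3$. Hence
$$1\le|D(b)\Delta(\xi)|\le|b|^{(8/\pi^2-5/6+o(1))h^3}.$$
Since $\pi^2>9.6$, this is a contradiction for large $h$. ∎

## 8. Proof of Theorem 4

Take $q=-t^2$, $\alpha=1$, $\eta=t$, $s=3$ and $w(n)=n(n+1)/2$. Thus $W(y)=y/(1-y)^3$.

Let $\lambda=(1+\sqrt5)/2$ and $\psi=-1/\lambda$. At $t=\psi$ we have
$$q=\psi/\lambda,\qquad \eta q=\lambda^{-3},\qquad F_i=\lambda^i(1-q^i)/\sqrt5.$$
Hence $\eta^iW(q^i)=5^{-3/2}F_i^{-3}$, and $\xi=5^{-3/2}\sum_{i\ge1} F_i^{-3}$.

Suppose that $\sum F_i^{-3}$ is rational. Put $X=\xi$ and choose the columns so that $\Delta=\Delta(\xi)\neq0$. A prime denotes conjugation in $\mathbb Q(\sqrt5)$, so $q'=1/q$ and $\eta'=\lambda$.

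**The two absolute values.** Lemma 2 gives $|\Delta|\le e^{O(h^2)}|q|^{5h^3/18}$.

We have $x_k=\psi^{-k}5^{-3/2}\sum_{i>k}F_i^{-3}$, and the last sum is rational. Therefore $x_k'=-q^kx_k=-q^kf(q^k)$, and
$$M'_{jk}=-\sum_{n\ge1}f_nq^{(j+n+1)k}-\sum_{n=1}^jf_n'\,q^{(j-n)k}.$$
Here $\sum|f_n|<\infty$. Also $f_n'=O(n^2)$, because $|\eta'q'^n|=\lambda^{2n+1}$. Lemma 3(ii) with $U=O(h^3)$ gives $|\Delta'|\le e^{O(h^2)}|q|^{h^3/6}$. Since $|q|=\lambda^{-2}$,
$$0<|\Delta\Delta'|\le e^{O(h^2)}\lambda^{-8h^3/9}.\tag{11}$$

**The denominator.** Let $t$ and $X$ be indeterminates again. Let $L_j(t)$ be the monic least common multiple of the polynomials $1-(-1)^nt^{2n+1}$ for $1\le n\le j$. Then $L_jf_n$ is a polynomial for $n\le j$.

Let $\omega$ be a root of unity, and let $l$ be the order of $-\omega^2$. Row $j$ of $\nabla H$ involves only $f_1,\dots,f_j$. Together with (7), this gives
$$-\operatorname{ord}_\omega(\nabla M)_{jk}\le(3-\mu)_+[k\ge l]+\operatorname{ord}_\omega L_j.$$
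Along any term of the determinant, the first summand adds up to at most $\min\{6l,\,3(h+3-l)_+\}$. So $D\Delta\in\mathbb Z[t^{\pm1},X]$ for
$$D(t)=\prod_{l<h+3}\Phi_l(-t^2)^{\min\{6l,\,3(h+3-l)\}}\ \prod_{j<h}L_j(t).$$
Up to sign, $D$ is a product of $O(h^2)$ cyclotomic polynomials.

Since $\int_0^1u\min\{6u,3(1-u)\}\,du=4/9$, the first product has degree $(16/(3\pi^2)+o(1))h^3$.

A root of $1-(-1)^nt^{2n+1}$ has order $d$ if $n$ is even and order $2d$ if $n$ is odd, for some divisor $d$ of $2n+1$. If $n\le j$ and $d>(2j+1)/3$, then $2n+1=d$. For such $d$, only one of the two orders occurs in $L_j$. Hence
$$\deg L_j\le\sum_{\substack{d\le2j+1\\ d\text{ odd}}}\varphi(d)+\sum_{\substack{d\le(2j+1)/3\\ d\text{ odd}}}\varphi(d)\sim\frac{80j^2}{9\pi^2}.$$
Altogether,
$$\deg D\le\Big(\frac{16}{3\pi^2}+\frac{80}{27\pi^2}+o(1)\Big)h^3=\Big(\frac{224}{27\pi^2}+o(1)\Big)h^3.$$

**Conclusion.** Choose an integer $v\ge1$ such that $v\xi$ is an algebraic integer. Since $\psi$ is a unit, $v^hD(\psi)\Delta$ is a nonzero algebraic integer.

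By the cyclotomic estimates of Section 4, $|D(\psi)D(\lambda)|=e^{O(h^2)}\lambda^{\deg D}$. With (11), the norm of this algebraic integer has absolute value at most
$$\lambda^{(224/(27\pi^2)-8/9+o(1))h^3}.$$
This tends to $0$ because $\pi^2>28/3$, a contradiction. ∎
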